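\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algorithmic}
\usepackage[margin=30mm]{geometry}
\usepackage[numbers,sort&compress]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\torso}[2]{#1\langle #2\rangle}

\begin{document}

\title{\bf A linear-time algorithm for finding a grid minor in a graph of large treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every graph of large treewidth has a large grid minor, as originally shown by Robertson and Seymour. Chekuri and Chuzhoy proved that a polynomial bound suffices. This article gives a deterministic algorithm that, for an $n$-vertex graph and an integer $g$, takes $g^{O(1)}n$ time and returns either a $g\times g$ grid minor or a tree decomposition of width $g^{O(1)}$. Earlier algorithms were exponential in $g$, or else randomised and superlinear in $n$. In particular, treewidth $k$ can be approximated within a polynomial factor in $k^{O(1)}n$ time. With randomisation the factor becomes $O(\sqrt{\log k})$, which matches the best factor known in polynomial time.
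\end{abstract}

\section{Introduction}

Two basic theorems promise a minor in every graph for which some parameter is large. The first concerns average degree. Mader \cite{Mader67} showed that large average degree forces a $K_t$-minor, and Kostochka \cite{Kostochka} and Thomason \cite{Thomason} showed that the threshold is $\Theta(t\sqrt{\log t})$. The second concerns treewidth, and so reaches sparse graphs too. Robertson and Seymour \cite{RS} showed that large treewidth forces a $g\times g$ grid minor. Chekuri and Chuzhoy \cite{CC} proved that treewidth $g^{O(1)}$ is enough, and the exponent was later reduced by Chuzhoy and Tan \cite{CT} and by Hajiaghayi \cite{Haj}.

Our subject is the time needed to find the promised minor in an $n$-vertex graph. For the first theorem, linear time is known. Reed and Wood \cite{RW} achieved it for fixed $t$ at exponential average degree, Dujmovi\'c, Harvey, Joret, Reed and Wood \cite{DHJRW} came within a factor $2+\epsilon$ of the threshold, and Bonnet et al.~\cite{BKLLM} achieved $t^{O(1)}n$ time at average degree $200t^2$. For the second theorem, the algorithms in \cite{CC,Haj} are randomised and superlinear in $n$. Linear time can be had through the treewidth algorithms of Bodlaender \cite{Bod} or Korhonen \cite{Kor}, but the dependence on $g$ is then exponential. We remove all three drawbacks:

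\begin{theorem}\label{main}
There is a deterministic algorithm that, given an $n$-vertex graph $G$ and an integer $g\geq2$, runs in $g^{O(1)}n$ time and returns either a $g\times g$ grid minor of $G$ or a tree decomposition of $G$ of width $g^{O(1)}$.
\end{theorem}

To our knowledge, no deterministic algorithm for this task was known even with running time polynomial in $g$ and $n$. The proof does not assume any version of the grid theorem.

The $g\times g$ grid has treewidth $g$. So Theorem~\ref{main} approximates treewidth $k$ within a polynomial factor in $k^{O(1)}n$ time, which to our knowledge was also open. The closest results are width $O(k^2)$ in $O(k^7n\log n)$ time by Fomin et al.~\cite{FLPSW}, width $2k+1$ in $2^{O(k)}n$ time \cite{Kor}, and width $2^{O(k)}$ in time linear in the size of the graph by Korhonen, Lokshtanov and Saurabh \cite{KLS}. The best width known in polynomial time is $O(k\sqrt{\log k})$, due to Feige, Hajiaghayi and Lee \cite{FHL}. We attain this width in linear time:

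\begin{theorem}\label{approx}
There is a randomised algorithm that, given an $n$-vertex graph $G$ and an integer $k\geq2$, runs in $k^{O(1)}n$ time and either returns a tree decomposition of $G$ of width $O(k\sqrt{\log k})$ or reports failure. If $G$ has treewidth at most $k$, then it fails with probability at most $\frac13$.
\end{theorem}

Theorem~\ref{main} supplies the opening step of many algorithms for graph minors. A planar graph $H$ is a minor of a grid of side $O(|V(H)|)$, as a visibility representation shows \cite{TT}. Thus in $|V(H)|^{O(1)}n$ time one finds an $H$-minor or a tree decomposition of width $|V(H)|^{O(1)}$. For complete minors, the grid provides the wall that the flat wall algorithm of Kawarabayashi, Thomas and Wollan \cite{KTW} takes as input.

Several of the ideas below come from earlier work. The outer recursion is that of Bodlaender \cite{Bod}, with the assignment of vertices to pairs from \cite{DHJRW}. Improving a decomposition from the top down with a data structure and tables follows Bodlaender et al.~\cite{BDDFLP}, and paying for exponential work on an exponentially smaller instance also appears in \cite{KLS}. Our search for the grid follows the outline of Diestel et al.~\cite{DJGT}. It uses the slicing technique of \cite{CT} and the path-of-sets systems of \cite{CC,LS}. The main new ingredients are Lemma~\ref{untangle}, which handles two families of the \emph{same} size and so turns exponential losses into additive ones, and an amortised use of the cut covers of Kratsch and Wahlstr\"om \cite{KW}.

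Finally, note that we do not improve the exponent in the grid theorem. Our width bound is $O(g^{318})$, and we have not tried to optimise it.

\section{Algorithm}

Graphs are simple and are given by a list of vertices and a list of edges. We write $N(C)$ for the set of vertices outside $C$ with a neighbour in $C$. For disjoint sets $A,B$ of equal size, an \emph{$A$--$B$ linkage} is a set of $|A|$ disjoint paths, each from $A$ to $B$. The \emph{grid} means the $g\times g$ grid. Define the following integers (and the fraction $\epsilon$), all polynomially bounded in $g$:
\begin{gather*}
t:=g^2,\quad d:=100t^2,\quad h:=20g^5,\quad \ell:=t^2,\quad \epsilon:=1/(2t^4),\quad L:=(1000\ell)^2/\epsilon,\\
\rho:=200L/\epsilon,\quad \kappa:=42L\rho^2,\quad y:=4h^3+(\ell+1)h,\quad p:=L\kappa^2y,\quad w:=240p^2.
\end{gather*}
Note that $K_t$ contains the grid. As soon as any step finds a grid minor, the whole computation stops and returns the corresponding branch sets in the input graph.

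Let $W$ be a set of $w$ vertices in a graph $H$. A \emph{splitter} for $W$ is a set $X$ of at most $w/8$ vertices such that each component of $H-X$ contains at most $3w/4$ vertices of $W$.

A \emph{separation} of $H$ is a map $\phi:V(H)\to\{-1,0,1\}$ such that no edge has ends with values $-1$ and $1$. Its \emph{order} is its number of zeros. For $Y\subseteq V(H)$, the \emph{torso} $\torso{H}{Y}$ is the graph on $Y$ in which two vertices are adjacent if $H$ has a path between them with no inner vertex in $Y$. Say $Y$ \emph{covers} a set $X\subseteq Y$ if for every separation $\phi$ there is a separation $\phi'$ of no larger order, with all its zeros in $Y$, such that $\phi'(x)\in\{\phi(x),0\}$ for all $x\in X$.

We use four known results.
\begin{enumerate}
\item[(A)] \cite{BKLLM} In a graph with $n\geq1$ vertices and at least $100t^2n$ edges, a $K_t$-minor can be found deterministically in $t^{O(1)}n$ time.
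\item[(B)] \cite[Theorem 3 and Corollary 1]{KW} For every graph $H$ and $X\subseteq V(H)$ there is a set $Y$ of $O(|X|^3)$ vertices that, for all $S,T,R\subseteq X$, contains a minimum $S$--$T$ vertex cut of $H-R$. (Cuts may meet $S\cup T$.) A randomised polynomial-time algorithm finds such a set with probability at least $\frac12$.
\item[(C)] \cite{Fred} For a tree $T$ of maximum degree at most 3, one can compute in linear time a sequence of partitions of $T$ into subtrees, called \emph{clusters}, as follows. The clusters of level $0$ are the single nodes, and the last level consists of $T$. Each cluster of level $j+1$ is the union of one or two clusters of level $j$, its \emph{children}. At most three edges leave each cluster, and level $j$ has at most $(5/6)^j|V(T)|$ clusters.
\item[(D)] \cite{Mader72}, see \cite[Theorem 1.4.3]{Diestel}. A graph of average degree at least $4D$ has a $(D+1)$-connected subgraph. The usual proof finds it in polynomial time.
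\end{enumerate}
In (B), the set $Y\cup X$ covers $X$. To see this, let $S,T,R$ be the sets of vertices of $X$ on which $\phi$ equals $1,-1,0$, and let the zeros of $\phi'$ be $R$ together with the minimum cut.

The main procedure shrinks the graph, recurses, and then repairs the width.

\begin{algorithm}[H]
\caption{\textsc{Decompose} (input: $n$-vertex graph $G$)}
\begin{algorithmic}[1]
\item[1:] If $n\leq w$, return a single bag. If $G$ has at least $dn$ edges, apply (A) and stop.
\item[2:] Greedily find a maximal matching $M$. Let $\lambda:=8(1+2wd)$.
\item[3:] If $|M|\geq n/\lambda$, run \textsc{Decompose}$(G/M)$. In every bag, replace each contracted edge by its two ends. Go to Step 7.
\item[4:] Let $B$ consist of the ends of $M$ and the vertices of degree greater than $d\lambda$. Consider each $u\notin B$ in turn. If some pair of vertices in $N(u)$ has fewer than $2w$ vertices assigned to it, then \emph{assign} $u$ to one such pair. Let $A$ be the set of assigned vertices.
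\newline [Since $M$ is maximal, $N(u)\subseteq B$ for all $u\notin B$.]
\item[5:] If $B\neq\emptyset$ and at least $d|B|$ pairs have an assigned vertex, then for each such pair contract one assigned vertex into a member of the pair. Apply (A) to the resulting graph on $B$ and stop.
\item[6:] Run \textsc{Decompose}$(G[A\cup B])$. For each $u\notin A\cup B$, attach the bag $N(u)\cup\{u\}$ to a bag that contains $N(u)$.
\newline [We prove below that such a bag exists.]
\item[7:] Apply \textsc{Refine} to the current tree decomposition of $G$ and return the result.
\end{algorithmic}
\end{algorithm}

Given a tree decomposition and a cluster $K$ of its tree, let $G_K$ be the subgraph induced by the union of the bags in $K$. Let $U_K$ be the set of vertices all of whose bags are in $K$, and let $\partial K:=V(G_K)\setminus U_K$. Let $\tp(K)$ be the set of vertices of $U_K$ that lie in $U_{K'}$ for no child $K'$ of $K$. Let $J:=cw^6$ for a sufficiently large constant $c$. A cluster is \emph{high} if its level exceeds $J$, and \emph{low} otherwise.

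\begin{algorithm}[H]
\caption{\textsc{Refine} (input: tree decomposition of $G$ with $O(n)$ bags of size at most $4w$)}
\begin{algorithmic}[1]
\item[1:] Duplicate bags so that the tree has maximum degree at most 3, and apply (C).
\item[2:] If there is a high cluster, then for every cluster $K$ compute a set $Y_K$ of $O(w^3)$ vertices that covers $\partial K$ in $G_K$, together with $\torso{G_K}{Y_K}$.
\item[3:] Let $Z:=\emptyset$. Process the clusters $K$ in order of decreasing level. While $\tp(K)$ has a vertex $v\notin Z$, perform Steps 4--8.
\item[4:] If $K$ is low, let $H:=G_K$. Otherwise call $K$, and each descendant $K'$ with $U_{K'}\cap Z\neq\emptyset$, \emph{open}. Let $Y$ be the union of $\partial K$, the sets $\tp(K')$ for open $K'$, and the sets $Y_{K'}$ for the non-open children $K'$ of open clusters. Let $H:=\torso{G_K}{Y}$.
\item[5:] Let $C$ be the component of $G-Z$ containing $v$, and let $W:=N(C)\cup\{v\}$. If $|W|<w$, let $X:=\emptyset$ and go to Step 8.
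\newline [Only $W$ and $C\cap V(H)$ are computed. We prove below that $|W|\leq w$.]
\item[6:] If $K$ is low, obtain a splitter $X$ for $W$ from \textsc{FindGrid}$(H,W)$.
\item[7:] If $K$ is high, search exhaustively for a splitter $X$ for $W$ in $H$. If there is none, run \textsc{FindGrid}$(G_K,W)$.
\newline [We prove below that this call finds the grid.]
\item[8:] Create the bag $W\cup(X\cap C)$, and \emph{place} $v$ and the vertices of $X\cap C$ in $Z$. Attach the new bag to the bag that placed the most recently placed vertex of $N(C)$, or to any earlier bag if $N(C)=\emptyset$.
\end{algorithmic}
\end{algorithm}

The last procedure returns a splitter or a grid minor. Its key subroutine is the following lemma, proved in Section~\ref{sec:untangle}. For a linkage $\PP$ and a set $\QQ$ of disjoint trees, a \emph{meeting} is a pair $(P,Q)\in\PP\times\QQ$ with a common vertex.

\begin{lemma}\label{untangle}
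Let $\PP$ be an $A$--$B$ linkage with at most $p$ paths, and let $\QQ$ be a set of at most $p$ disjoint trees of maximum degree at most $10$. In the union of these paths and trees, one can find a grid minor or an $A$--$B$ linkage that has at most $\epsilon p^2$ meetings with $\QQ$.
\end{lemma}

To \emph{untangle} $\PP$ from $\QQ$ is to replace $\PP$ by this linkage.

\begin{algorithm}[H]
\caption{\textsc{FindGrid} (input: graph $H$ and set $W$ of $w$ vertices; initially $X=\emptyset$)}
\begin{algorithmic}[1]
\item[1:] If no component of $H-X$ contains more than $3w/4$ vertices of $W$, return $X$. Otherwise work inside that component, and call its vertices in $W$ \emph{terminals}.
\newline [A \emph{request} consists of disjoint sets $A,B$ of terminals with $|A|=|B|$, and asks for at least $|A|/8$ disjoint paths from $A$ to $B$. Whenever a request fails, add a minimum $A$--$B$ cut to $X$ and return to Step 1.]
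\item[2:] Start with a tree consisting of one terminal, and repeat the following until it contains $80p^2$ terminals. Make a request with $A$ the set of terminals in the tree. Take one of the paths that avoids all vertices of degree 10 in the tree. Add its subpath from its last vertex in the tree to the next terminal.
\item[3:] Find disjoint subtrees $T_1,\dots,T_p$, each containing at least $8p$ terminals. For all $i<j$, request $p$ disjoint paths from $T_i$ to $T_j$, and shorten them to meet $T_i\cup T_j$ only in their ends. Untangle this linkage $\PP_{ij}$ from the other $p-2$ trees.
\item[4:] Choose $t$ trees so that at most $t^3\epsilon p$ paths, in the linkages between chosen trees, meet a third chosen tree. Discard these paths and all unchosen trees.
\item[5:] Consider the pairs $e$ of chosen trees in turn. If a path of $\PP_e$ has no inner vertex, \emph{select} it. Otherwise let $\QQ$ be the set of interiors of the paths in $\PP_e$, and untangle $\PP_f$ from $\QQ$ for every later pair $f$. Select a path of $\PP_e$ whose interior meets the fewest paths of the later linkages, and discard the paths that it meets.
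\item[6:] The chosen trees and selected paths form a $K_t$-minor. Stop.
\end{algorithmic}
\end{algorithm}

\section{Correctness of Algorithm}

We show that \textsc{Decompose} returns a grid minor, or a tree decomposition with $O(n)$ bags of size at most $2w$. The three procedures are treated in order, and then Lemma~\ref{untangle} is proved.

\subsection{\textsc{Decompose}}

Every graph to which we recurse or apply (A) is a minor of $G$. In Step 3 the recursive call has at most $(1-1/\lambda)n$ vertices, and the resulting bags have size at most $4w$. In Step 5 the graph on $B$ has at least $d|B|$ edges, so (A) applies.

Consider Step 6. Since $|M|<n/\lambda$ and $G$ has fewer than $dn$ edges, $|B|\leq4n/\lambda$. Since Step 5 did not apply, $|A|\leq2wd|B|$. Thus $|A\cup B|\leq n/2$. Let $u\notin A\cup B$, and let $x,x'\in N(u)$ be distinct. As $u$ was not assigned, $x$ and $x'$ have $2w$ common neighbours in $A$. Suppose they share no bag. Among the bags containing $x$, take the one nearest to the bags containing $x'$. It contains $x$ and all these common neighbours, so it has more than $2w$ vertices, a contradiction. By the Helly property of subtrees, some bag contains $N(u)$. Hence Step 7 again receives bags of size at most $4w$.

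\subsection{\textsc{Refine}}

A vertex of $\partial K$ lies in both bags of an edge leaving $K$, so $|\partial K|\leq12w$. The set $\tp(K)$ lies in one bag, so $|\tp(K)|\leq4w$. Each vertex is in $\tp(K)$ for exactly one $K$, namely the lowest cluster containing all its bags. For a vertex of $\partial K$, this cluster is a proper ancestor of $K$. Also $N(U_K)\subseteq\partial K$, and if $K$ and $K'$ are disjoint then $U_{K'}$ avoids $G_K$.

\begin{lemma}\label{covers}
\begin{enumerate}
\item[(a)] Let $K_1,\dots,K_r$ be disjoint descendants of $K$, and suppose $Y_i$ covers $\partial K_i$ in $G_{K_i}$. Let $X:=V(G_K)\setminus\bigcup_iU_{K_i}$ and $Y:=X\cup\bigcup_iY_i$. Then $Y$ covers $X$ in $G_K$, and $\torso{G_K}{Y}$ is the union of $G[X]$ and the graphs $\torso{G_{K_i}}{Y_i}$.
\item[(b)] If $Y$ covers $X$ in $H$, and $Y'$ covers $X$ in $\torso{H}{Y}$, then $Y'$ covers $X$ in $H$.
\item[(c)] Suppose $Y$ covers $W$ in $H$. Every splitter for $W$ in $\torso{H}{Y}$ is a splitter in $H$. If $W$ has a splitter in $H$, then it has one in $\torso{H}{Y}$.
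\end{enumerate}
\end{lemma}

\begin{proof}
(a) Given a separation of $G_K$, replace its restriction to each $G_{K_i}$ in turn by the separation that $Y_i$ provides. Values on $\partial K_i$ change only to $0$, so we still have a separation. The order does not increase, and no other set $U_{K_j}$ is affected. In the end all zeros lie in $Y$. For the second claim, a path with ends in $Y$ and no inner vertex in $Y$ is an edge of $G[X]$ or lies in some $G_{K_i}$.

(b) A separation of $H$ whose zeros lie in $Y$ restricts to a separation of $\torso{H}{Y}$. Conversely, every separation of $\torso{H}{Y}$ extends to $H$ without new zeros, since the neighbourhood of each component of $H-Y$ is a clique in the torso. So we may apply the first cover, restrict, apply the second cover, and extend.

(c) For $X\subseteq Y$, two vertices of $Y$ are connected in $H-X$ exactly when they are connected in $\torso{H}{Y}-X$. This gives the first claim. Given a splitter $X$ in $H$, divide the components of $H-X$ into two sides, each with at most $3w/4$ vertices of $W$. (Put components on one side, in decreasing order of their share of $W$, until that side has at least $w/4$ vertices of $W$ or none remain.) Apply the cover to this separation. The zeros of the new separation form a splitter in the torso.
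\end{proof}

When $K$ is processed, $\partial K\subseteq Z$, and so $C\subseteq U_K$. If $K$ is high, then $v$ and every vertex of $Z\cap U_K$ lie in $\tp(K')$ for some open $K'$. By Lemma~\ref{covers}(a), $Y$ covers a set containing $v$ and $Z\cap V(G_K)$, and in particular $Y$ covers $W$. By the definition of the torso, $C\cap Y$ is the component of $H-Z$ containing $v$, and $N(C)$ is its neighbourhood in $H$. So Step 5 can be carried out in $H$. By Lemma~\ref{covers}(c), Step 7 either finds a splitter in $G_K$, or shows that none exists. In the latter case \textsc{FindGrid} must return the grid.

We claim that every component of $G-Z$ always has fewer than $w$ neighbours. This holds initially, and it gives $|W|\leq w$ in Step 5. Step 8 replaces $C$ by smaller components $C'$. If $|W|<w$, then $N(C')\subseteq W$. Otherwise $C'$ lies in one component of $G_K-X$, and each neighbour of $C'$ is in $X$ or is a vertex of $W$ in that component. Thus $|N(C')|\leq w/8+3w/4<w$, proving the claim.

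Every bag has size at most $w+w/8$, and every vertex is eventually placed. Each edge lies in the bag that places its later end. If $N(C)\neq\emptyset$, then the step that created the component $C$ placed a vertex of $N(C)$, and its bag contains all of $N(C)$. So the new bag is attached to a bag containing $N(C)$. It follows that the bags containing any given vertex form a subtree. Hence \textsc{Refine} returns a tree decomposition with at most $n$ bags of size at most $2w$.

\subsection{\textsc{FindGrid}}

A failed request adds fewer than $|A|/8$ vertices to $X$. If the procedure then continues, the new component avoids $A$ or $B$, so at least $|A|$ terminals are lost. Fewer than $w/4$ terminals are lost in this way, and the last failed request has $|A|\leq w/2$. Thus there are at most $w$ restarts, and $|X|\leq w/8$. So a set returned in Step 1 is a splitter. Now suppose that no request fails.

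Consider Step 2. The tree contains $j\leq w/3$ terminals, so there are enough other terminals to form $B$. Its leaves are terminals, so it has fewer than $j/8$ vertices of degree 10. Hence one of the paths avoids them, and the maximum degree stays at most 10.

In Step 3, root the tree and repeatedly remove a minimal rooted subtree containing at least $8p$ terminals. Each has at most $80p$ terminals, so we obtain $p$ subtrees. A request with $|A|=|B|=8p$ gives $p$ paths. After untangling, $\PP_{ij}$ still meets $T_i\cup T_j$ only in its ends.

For Step 4, the linkages $\PP_{ij}$ have at most $\epsilon p^4$ meetings with third trees in total. A uniformly random choice of $t$ trees includes three given trees with probability at most $(t/p)^3$. So the expected number of paths to be discarded is at most $t^3\epsilon p$, and the method of conditional expectations finds a suitable choice.

Finally consider Step 5. Untangling preserves the size of a linkage. Suppose that $|\PP_e|\geq p/2$. After untangling, the later linkages have at most $\frac12t^2\epsilon p^2$ meetings with $\QQ$ in total, so at most $t^2\epsilon p$ paths are discarded. Over Steps 4 and 5, each linkage thus loses at most
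$$t^3\epsilon p+\tbinom t2t^2\epsilon p\leq t^4\epsilon p=p/2$$
paths, which justifies the supposition by induction. An untangled linkage lies in the union of the old linkage and $\QQ$. So the interiors of its paths still avoid the chosen trees and the interiors of previously selected paths. Hence Step 6 yields a $K_t$-minor.

\subsection{Slices}

Let $\PP$ be an $A$--$B$ linkage, let $\QQ$ be a set of disjoint trees, and let $H$ be the union of these paths and trees. Say $\PP$ is \emph{tight} for $\QQ$ if no $A$--$B$ linkage in $H$ has fewer edges outside the trees. Any linkage can be made tight by replacing it with one that minimises this number.

A \emph{frontier} is a set that has one vertex on each path of $\PP$ and meets every path from $A$ to $B$ in $H$. Direct the paths of $\PP$ from $A$ to $B$, and write $F\leq F'$ if on each of them $F$ comes no later than $F'$. The definition immediately gives the following.
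\begin{itemize}
\item[$(*)$] A connected subgraph of $H$ that avoids a frontier $F$ does not meet the paths of $\PP$ both before and after $F$.
\end{itemize}
For each meeting $(P,Q)$, \emph{mark} the last vertex of $P$ that lies in $Q$. Distinct meetings give distinct marked vertices.

\begin{lemma}\label{slices}
Let $a,b$ be positive integers. Suppose that $\PP$ is tight for $\QQ$, has $r$ paths, and has at least $a(b+2r)$ meetings with $\QQ$. Then one can find frontiers $F_0\leq\dots\leq F_a$ such that, for $1\leq s\leq a$, at least $b$ marked vertices lie strictly between $F_{s-1}$ and $F_s$.
\end{lemma}

\begin{proof}
The sets $A$ and $B$ are frontiers. Let $x\notin B$ be marked. The edge $e$ that follows $x$ on its path is in no tree of $\QQ$. Every edge of $H$ outside the trees is used by $\PP$, so tightness implies that $H-e$ has no $A$--$B$ linkage. By Menger's theorem, $r-1$ vertices separate $A$ from $B$ in $H-e$. Together with $x$ they form a frontier. So every marked vertex lies in a frontier.

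Given frontiers $F$ and $F'$, take the earlier of their two vertices on each path. We claim that the resulting set is a frontier. A path from $A$ to $B$ that avoids it has a subpath, with no inner vertex on $\PP$, from a vertex before both $F$ and $F'$ to a vertex after one of them. This contradicts $(*)$. By symmetry, the later vertices also form a frontier. Hence we can take $A$, $B$ and one frontier through each marked vertex, and sort their vertices separately along each path. This gives a chain of frontiers from $A$ to $B$ whose union contains all marked vertices.

Let $F_0:=A$. Let $F_s$ be the first member of the chain such that at least $b$ marked vertices lie strictly between $F_{s-1}$ and $F_s$. No marked vertex lies strictly between consecutive members of the chain, so this number is less than $b+r$. Thus at most $r+s(b+2r)$ marked vertices lie on or before $F_s$. For $s<a$, this leaves at least $b$ strictly between $F_s$ and $B$, and the process continues.
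\end{proof}

\subsection{Path-of-sets systems}

Disjoint vertex sets $A,B$ of equal size are \emph{linked} in a graph if it has an $A'$--$B'$ linkage for all $A'\subseteq A$ and $B'\subseteq B$ with $|A'|=|B'|$. A \emph{system} consists of
\begin{itemize}
\item disjoint connected subgraphs $S_1,\dots,S_\ell$,
\item for each $i$, sets $A_i,B_i$ of size $h$ that are linked in $S_i$, and
\item for each $i<\ell$, a $B_i$--$A_{i+1}$ linkage, where all these paths are disjoint and have no inner vertex in any $S_j$.
\end{itemize}
The next lemma is due to Leaf and Seymour \cite{LS} and Chekuri and Chuzhoy \cite{CC}, with better parameters. We give a proof that can be implemented in linear time.

\begin{lemma}\label{system}
Given a system, one can find a grid minor.
\end{lemma}

\begin{proof}
We show that in each $S_i$ one can find a grid minor, or $t$ disjoint paths from $A_i$ to $B_i$ such that any two are joined by a path in $S_i$ avoiding the others. This suffices. Take such paths in $S_i$ for each odd $i$, and concatenate them into $t$ disjoint paths, using that $A_i$ and $B_i$ are linked for even $i$. There are at least $\binom t2$ odd indices. Using each to join one pair gives a $K_t$-minor.

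Fix $i$, and let $\PP$ be an $A_i$--$B_i$ linkage in $S_i$. Let $\Gamma$ be the graph on $\PP$ in which two paths are adjacent if they are joined by a path in $S_i$ with no inner vertex on $\PP$. Then $\Gamma$ is connected. If a spanning tree of $\Gamma$ has $t$ leaves, then these leaves are the required paths.

Take a spanning tree of $\Gamma$. Suppose that a vertex $x$ is incident to a non-tree edge, and that all vertices within distance 2 of $x$ in the tree have degree 2 in the tree. Add this edge, and delete the second edge from $x$ on the tree path between its ends. This increases the number of leaves. Repeat as long as possible. We may assume that the final tree has fewer than $t$ leaves. It then has fewer than $2t$ vertices of degree other than 2, and fewer than $2t$ maximal paths of vertices of degree 2. Let $r:=8g^3+2(g+2)$. Since $h\geq2t(r+5)$, one of these paths has at least $r+4$ vertices. So $\Gamma$ has a path of $r$ vertices that all have degree 2 in $\Gamma$.

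Divide this path into a \emph{stretch} of $g+2$ vertices, a \emph{middle} of $8g^3$ vertices, and another stretch. Take a linkage from the first vertices of the paths in the middle to the last vertices of $8g^3$ members of $\PP$ outside the middle and the stretches. Each of its paths traces a walk in $\Gamma$, which must traverse a stretch. So at least $4g^3$ of them traverse the same stretch $P_0,\dots,P_{g+1}$, where $P_0$ is next to the middle. Each of these has a subpath from $P_0$ to $P_{g+1}$ whose interior meets $P_1,\dots,P_g$ and no other member of $\PP$. Let $\QQ$ be the set of these interiors.

Replace $P_1,\dots,P_g$ by a linkage with the same ends that is tight for $\QQ$, and let $\Gamma'$ be the new version of $\Gamma$. Let $C$ be the component containing $P_1,\dots,P_g$ after the other members of $\PP$ are deleted from $S_i$. Then $C$ contains $\QQ$ and the new paths, and it has neighbours on $P_0$ and $P_{g+1}$ only. So paths outside the stretch have the same neighbours in $\Gamma'$ as in $\Gamma$. If $P_0$, $P_{g+1}$ or a new path has degree other than 2 in $\Gamma'$, then $\Gamma'$ has fewer vertices of degree 2 than $\Gamma$, and we start again with the new linkage. This happens at most $h$ times.

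Otherwise all these degrees are 2. The new paths induce a connected subgraph of $\Gamma'$. Each of $P_0$ and $P_{g+1}$ has a neighbour among them and a neighbour outside the stretch. So the new paths can be numbered so that $P_0,P'_1,\dots,P'_g,P_{g+1}$ is an induced path in $\Gamma'$. Hence every $Q\in\QQ$ meets every $P'_j$. Moreover, for each $j<g$, it contains a \emph{rung}: a path from $P'_j$ to $P'_{j+1}$ with no inner vertex on a new path.

There are at least $4g^4$ meetings, so Lemma~\ref{slices} applies with $a=g^2$ and $b=2g^2+1$. More than $2g$ members of $\QQ$ have a marked vertex strictly between $F_{s-1}$ and $F_s$, so one of them, $Q_s$, avoids both frontiers. By $(*)$, $Q_s$ meets the new paths only strictly between $F_{s-1}$ and $F_s$. In particular the $Q_s$ are distinct. For $1\leq j,k\leq g$, let the branch set $(j,k)$ be the part of $P'_j$ after $F_{(k-1)g}$, up to and including $F_{kg}$. For $j<g$, join it to the branch set $(j+1,k)$ by a rung in $Q_{(k-1)g+j}$. This is a grid minor.
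\end{proof}

\subsection{Proof of Lemma~\ref{untangle}}\label{sec:untangle}

Make $\PP$ tight for $\QQ$. We may assume that there are more than $\epsilon p^2$ meetings, and by Lemma~\ref{system} it suffices to find a system. Let $D:=p/\rho$, which is an integer of size at least $2h$. Let $b:=100Dp=\epsilon p^2/(2L)$. Since $L(b+2p)\leq\epsilon p^2$, Lemma~\ref{slices} gives frontiers $F_0\leq\dots\leq F_L$.

For $P\in\PP$ and $1\leq s\leq L$, let $P[s]$ be the subpath of $P$ from $F_{s-1}$ to $F_s$, and let $P(s)$ be its interior. The \emph{segments} of \emph{slice} $s$ are the nonempty paths $P(s)$. Its \emph{pieces} are the components of $Q-(F_{s-1}\cup F_s)$, for $Q\in\QQ$, that meet one of its segments. By $(*)$, a piece meets the paths of $\PP$ only in segments of its own slice, and pieces of different slices are disjoint. A piece is \emph{whole} if it is a member of $\QQ$. Every other piece has a neighbour, in its tree, that lies in $F_{s-1}\cup F_s$. Choose one such neighbour as its \emph{anchor}. A vertex is the anchor of at most 10 pieces over all slices.

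\medskip\noindent\emph{Routers.} Consider the bipartite intersection graph of the segments and pieces of slice $s$. It has at most $p$ segments, at most $p$ whole pieces, and at most $20p$ other pieces. It has at least $b$ edges, one for each marked vertex. Using (D), repeatedly remove the edges of a $(D+1)$-connected subgraph, called a \emph{router}, until fewer than $44Dp<b/2$ edges remain. Each router has at least $D^2$ edges, so the slice has at most $21p^2/D^2=21\rho^2$ routers. Suppose that the routers contain $\alpha_s$ segments and $\beta_s$ pieces in total. Then $\alpha_s\beta_s\geq b/2$, and hence
$$\sum_{s=1}^L\max\{\alpha_s,\beta_s\}\geq L\sqrt{b/2}=\tfrac12p\sqrt{\epsilon L}=500\ell p.$$

Say $P$ is \emph{served} in slice $s$ if there is a router $R$ of that slice such that
\begin{enumerate}
\item[(i)] $P(s)$ meets at least $h$ pieces of $R$, or
\item[(ii)] (i) holds for no router of the slice, but $P$ contains the anchor of a piece $e_s(P)$ of $R$.
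\end{enumerate}
Fix one choice of $R$, and of $e_s(P)$ in case (ii). The router $R$ together with the case is the \emph{class} of the pair $(P,s)$. There are at most $42L\rho^2=\kappa$ classes. Note that $e_s$ is injective.

Every segment in a router satisfies (i). Each path contains the anchors of at most 20 pieces of a given slice, and there are at most $p$ whole pieces over all slices. So the number of served pairs is at least $(500\ell p-p)/20\geq24\ell p$.

A vertex $x$ of $P$ lies in $P[s]$ for at most 12 served pairs $(P,s)$. Indeed, at most two such paths $P[s]$ have an edge, and for each of the others $x$ is the anchor of a piece of slice $s$. Since interval graphs are perfect, we can keep at least a twelfth of the served pairs so that, for each $P$, the kept paths $P[s]$ are disjoint. Thus at least $2\ell p$ pairs are kept. Say $P$ \emph{belongs} to the classes of its kept pairs.

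\medskip\noindent\emph{A chain of classes.} Call $P$ \emph{bad} if it belongs to two classes that have fewer than $y$ paths in common. There are at most $\kappa^2y$ bad paths, and they account for at most $L\kappa^2y=p$ kept pairs. So some path that is not bad belongs to at least $2\ell-1\geq\ell+2$ classes. We obtain classes numbered $0,\dots,\ell+1$, in slices $s_0<\dots<s_{\ell+1}$, any two of which have at least $y$ paths in common. Let $R_i$ be the router of class $i$.

In a class of case (ii) in slice $s$, say $P$ and $P'$ \emph{conflict} if $P[s]$ meets $e_s(P')$ or $P'[s]$ meets $e_s(P)$. Each $P[s]$ meets fewer than $h$ pieces of the router. So the conflict graph has an orientation with outdegrees less than $h$, and can be greedily coloured with $2h$ colours. In a class of case (i) there are no conflicts. Since $y-\ell h\geq(2h)^2h$, we can successively choose disjoint sets $\BB_0,\dots,\BB_\ell$ of $h$ paths each, such that the paths of $\BB_i$ belong to classes $i$ and $i+1$ and have no conflict in either class.

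\medskip\noindent\emph{The system.} For $1\leq i\leq\ell$, let $S_i$ be the subgraph induced by the segments and pieces of $R_i$, together with the paths $P[s_i]$ for $P\in\BB_{i-1}\cup\BB_i$. Let $A_i$ be the set of first vertices of $P[s_i]$ for $P\in\BB_{i-1}$. Let $B_i$ be the set of last vertices of $P[s_i]$ for $P\in\BB_i$. Join $B_i$ to $A_{i+1}$ along the paths of $\BB_i$.

Segments and pieces of different slices are disjoint and avoid $F_0,\dots,F_L$, and the kept subpaths of each $P$ are disjoint. So the $S_i$ are disjoint. Each $S_j$ meets a path $P$ only within $P[s_j]$, so the joining paths have no inner vertex in any $S_j$. They are disjoint since the sets $\BB_i$ are. Each $S_i$ is connected by (i) and (ii).

It remains to show that $A_i$ and $B_i$ are linked in $S_i$. Let $A'\subseteq A_i$ and $B'\subseteq B_i$ have equal size, and let $Z$ be a set of fewer than $|A'|$ vertices. A vertex lies in at most one segment and at most one piece, so $Z$ meets fewer than $2h\leq D$ members of $R_i$. The remaining members therefore form a connected subgraph $C$ of $S_i-Z$.

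In case (i), some path $P[s_i]$ starting in $A'$ avoids $Z$. It meets at least $h$ pieces of $R_i$, and one of these lies in $C$. In case (ii), the sets $V(P[s_i])\cup V(e_{s_i}(P))$, for $P\in\BB_{i-1}$, are connected and pairwise disjoint. So one that contains a vertex of $A'$ avoids $Z$, and its piece lies in $C$. In both cases $S_i-Z$ has a path from $A'$ to $C$. The same holds for $B'$. By Menger's theorem there is an $A'$--$B'$ linkage. \qed

\section{Time Complexity}

We use a random access machine with logarithmic word size, and assume $g\leq n$, as otherwise a single bag suffices. In this section \emph{linear} means $w^{O(1)}$ times the number of vertices and edges of the graph at hand.

First consider \textsc{FindGrid}. A maximum set of disjoint paths, or a minimum cut, takes at most $w$ augmentations. A tight linkage is a minimum-cost flow with costs $0$ and $1$. Each of its augmentations is a shortest path computation with non-negative integer reduced costs, in which the distance to the sink is at most the number of vertices. With buckets this takes linear time. Lemma~\ref{slices} uses one cut computation for each marked vertex. The intersection graphs, and the graphs $\Gamma$, are computed by graph searches. The procedure makes $w^{O(1)}$ computations of these kinds, and all other work is on objects of size $w^{O(1)}$. Hence \textsc{FindGrid} runs in linear time.

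Now consider \textsc{Refine}. Let $n_j$ be the number of clusters of level $j$, so that $n_j=O((5/6)^jn)$. The graph is $4w$-degenerate, so after linear preprocessing we can construct any subgraph $G[X]$ in $w^{O(1)}|X|$ time. The sets $\partial K$ and $\tp(K)$ take $w^{O(1)}$ time per cluster. Steps 4--8 are performed at most $4w$ times for each cluster.

\medskip\noindent\emph{Low clusters.} A low cluster with $r$ nodes takes $w^{O(1)}r$ time. The clusters of one level partition the tree, and there are at most $J+1$ low levels. So the total is linear.

\medskip\noindent\emph{Step 2.} Work from level 0 upwards. By Lemma~\ref{covers}(a), the union of $\partial K$, $\tp(K)$ and the covers of the children of $K$ covers $\partial K$. Its torso has $O(w^3)$ vertices and is obtained from the torsos of the children. By (B), $\partial K$ has a cover of size $O(w^3)$ in this torso, where the constant does not depend on the torso. By Lemma~\ref{covers}(b), this cover can serve as $Y_K$.

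To find it, build a table of minimum covers for all labelled graphs of this size and all subsets of their vertices. The table has $2^{O(w^6)}$ entries, and each is computed by brute force in $2^{O(w^3)}$ time. By the choice of $c$, the table takes at most $(6/5)^J$ time to build. Step 2 is performed only if a high cluster exists, in which case $(6/5)^J=O(n)$. With the table stored in a trie, each cluster takes $w^{O(1)}$ time. So Step 2 is linear.

\medskip\noindent\emph{High clusters.} Processing a cluster $K$ places at most $q:=4w^2$ vertices, all in $U_K$. Let $a(K)$ be the largest among the level of $K$ and the levels of those ancestors that place a vertex of $U_K$. While $K$ is processed, $|Z\cap U_K|\leq q(a(K)+1)$. Each placed vertex opens at most one cluster of each level, and we flag these clusters, up to the current one, when the vertex is placed. So $H$ has size $(w(a(K)+1))^{O(1)}$, and is constructed within the same time bound by Lemma~\ref{covers}(a).

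The exhaustive search tries every partition of $W$ into $S,T,R$ with $|S|,|T|\leq3w/4$, and computes a minimum $S$--$T$ cut in $H-R$. As in Lemma~\ref{covers}(c), a splitter exists if and only if one of these cuts, together with $R$, has size at most $w/8$. Thus $K$ takes $3^w(w(a(K)+1))^{O(1)}$ time.

A cluster with $a(K)=j$ has level $j$, or it has lower level and $U_K$ contains one of the at most $qn_j$ vertices placed by clusters of level $j$. So there are at most $(1+qj)n_j$ such clusters, and
\begin{equation}\label{sum}
\sum_K\big(w(a(K)+1)\big)^{O(1)}\leq\sum_j(1+qj)\,n_j\,\big(w(j+1)\big)^{O(1)}\leq w^{O(1)}n.
\end{equation}
For high clusters only the terms with $j>J$ occur. For these $3^w\leq(6/5)^{j/2}$, so the extra factor $3^w$ is absorbed by the decay of $n_j$. The call to \textsc{FindGrid} in Step 7 happens at most once. Hence \textsc{Refine} is linear.

\medskip
Finally consider \textsc{Decompose}. Step 1 reads at most $dn$ edges. In Step 4 there are at most $(d\lambda)^2n$ pairs to consider, and they are given consecutive numbers by radix sort. Radix sort also removes parallel edges after contractions. In Step 6, root the decomposition and take the highest bag containing each vertex of $N(u)$. The deepest of these bags contains $N(u)$. So one call, excluding recursion, takes $w^{O(1)}n$ time, as does undoing its contractions. It recurses at most once, on at most $(1-1/\lambda)n$ vertices. Since $\lambda=w^{O(1)}$, the total time is $w^{O(1)}n=g^{O(1)}n$. This proves Theorem~\ref{main}.

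\section{Approximating Treewidth}

We now prove Theorem~\ref{approx}. We use the following result of Feige, Hajiaghayi and Lee \cite{FHL}. Call a separation \emph{$\gamma$-balanced} if each of the values $1$ and $-1$ is taken by at most $\gamma|W|$ vertices of $W$. There is a randomised polynomial-time algorithm that, given $H$ and $W$ with a $\frac23$-balanced separation of order at most $s$, finds a $\frac34$-balanced separation of order $O(s\sqrt{\log|W|})$ with probability at least $\frac12$.

Set $d:=k+1$ and $w:=\lceil c'k\sqrt{\log k}\,\rceil$, where the constant $c'$ is large enough that this order is at most $w/8$ when $s=k+1$ and $|W|=w$. Run \textsc{Decompose} with the following changes.
\begin{itemize}
\item Report failure instead of applying (A).
\item Treat every cluster as high. In Step 7 of \textsc{Refine}, repeat the above algorithm on $H$ until it produces a splitter.
\item In Step 2 of \textsc{Refine}, use the table if $n\geq(6/5)^J$. Otherwise obtain each cover as the union of $O(J)$ independent runs of the algorithm in (B). These covers still have size $w^{O(1)}$.
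\end{itemize}
The torsos are computed correctly even if some set fails to be a cover, and the first claim of Lemma~\ref{covers}(c) does not use the covering property. So any decomposition returned is valid and has width less than $2w$.

Suppose that $G$ has treewidth at most $k$. Then so does every minor of $G$, and none is dense enough to trigger a report of failure. The calls with $n<(6/5)^J$ compute $2^{O(J)}$ covers in total. A superset of a cover is a cover, so with a suitable constant all of them are correct with probability at least $\frac9{10}$.

Every set $W$ has a $\frac23$-balanced separation of order at most $k+1$ in $G_K$, by a standard property of treewidth. While the covers are correct, $W$ also has one in $H$, and so Step 7 needs at most two attempts in expectation. By \eqref{sum}, the expected time spent before any incorrect cover appears is $w^{O(1)}n$. Stop and report failure after ten times this bound. By Markov's inequality, the probability of failure is at most $\frac1{10}+\frac1{10}<\frac13$. This proves Theorem~\ref{approx}.

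\begin{thebibliography}{99}\small

\bibitem{Bod} H.~L. Bodlaender. A linear-time algorithm for finding tree-decompositions of small treewidth. \emph{SIAM J. Comput.}, 25:1305--1317, 1996.

\bibitem{BDDFLP} H.~L. Bodlaender, P.~G. Drange, M.~S. Dregi, F.~V. Fomin, D.~Lokshtanov, and M.~Pilipczuk. A $c^kn$ 5-approximation algorithm for treewidth. \emph{SIAM J. Comput.}, 45:317--378, 2016.

\bibitem{BKLLM} \'E.~Bonnet, T.~Korhonen, H.~Le, J.~Li, and T.~Masa\v{r}\'{\i}k. Separator theorem for minor-free graphs in linear time. In \emph{Proc. STOC}, 2026. arXiv:2512.01587.

\bibitem{CC} C.~Chekuri and J.~Chuzhoy. Polynomial bounds for the grid-minor theorem. \emph{J. ACM}, 63(5), 2016.

\bibitem{CT} J.~Chuzhoy and Z.~Tan. Towards tight(er) bounds for the excluded grid theorem. \emph{J. Combin. Theory Ser. B}, 146:219--265, 2021.

\bibitem{Diestel} R.~Diestel. \emph{Graph Theory}. Springer, 5th edition, 2017.

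\bibitem{DJGT} R.~Diestel, T.~R. Jensen, K.~Yu. Gorbunov, and C.~Thomassen. Highly connected sets and the excluded grid theorem. \emph{J. Combin. Theory Ser. B}, 75:61--73, 1999.

\bibitem{DHJRW} V.~Dujmovi\'c, D.~J. Harvey, G.~Joret, B.~Reed, and D.~R. Wood. A linear-time algorithm for finding a complete graph minor in a dense graph. \emph{SIAM J. Discrete Math.}, 27:1770--1774, 2013.

\bibitem{FHL} U.~Feige, M.~Hajiaghayi, and J.~R. Lee. Improved approximation algorithms for minimum weight vertex separators. \emph{SIAM J. Comput.}, 38:629--657, 2008.

\bibitem{FLPSW} F.~V. Fomin, D.~Lokshtanov, M.~Pilipczuk, S.~Saurabh, and M.~Wrochna. Fully polynomial-time parameterized computations for graphs and matrices of low treewidth. \emph{ACM Trans. Algorithms}, 14(3), 2018.

\bibitem{Fred} G.~N. Frederickson. Ambivalent data structures for dynamic 2-edge-connectivity and $k$ smallest spanning trees. \emph{SIAM J. Comput.}, 26:484--538, 1997.

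\bibitem{Haj} M.~Hajiaghayi. A polynomial-time sixth-power excluded grid theorem. arXiv:2611.16755, 2026.

\bibitem{KTW} K.~Kawarabayashi, R.~Thomas, and P.~Wollan. A new proof of the flat wall theorem. \emph{J. Combin. Theory Ser. B}, 129:204--238, 2018.

\bibitem{Kor} T.~Korhonen. A single-exponential time 2-approximation algorithm for treewidth. In \emph{Proc. FOCS}, 2021.

\bibitem{KLS} T.~Korhonen, D.~Lokshtanov, and S.~Saurabh. Courcelle's theorem in truly linear FPT. arXiv:2607.11230, 2026.

\bibitem{Kostochka} A.~V. Kostochka. Lower bound of the Hadwiger number of graphs by their average degree. \emph{Combinatorica}, 4:307--316, 1984.

\bibitem{KW} S.~Kratsch and M.~Wahlstr\"om. Representative sets and irrelevant vertices: new tools for kernelization. \emph{J. ACM}, 67(3), 2020. Numbering as in arXiv:1111.2195.

\bibitem{LS} A.~Leaf and P.~Seymour. Tree-width and planar minors. \emph{J. Combin. Theory Ser. B}, 111:38--53, 2015.

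\bibitem{Mader67} W.~Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. \emph{Math. Ann.}, 174:265--268, 1967.

\bibitem{Mader72} W.~Mader. Existenz $n$-fach zusammenh\"angender Teilgraphen in Graphen gen\"ugend grosser Kantendichte. \emph{Abh. Math. Sem. Univ. Hamburg}, 37:86--97, 1972.

\bibitem{RW} B.~Reed and D.~R. Wood. A linear-time algorithm to find a separator in a graph excluding a minor. \emph{ACM Trans. Algorithms}, 5(4), 2009.

\bibitem{RS} N.~Robertson and P.~D. Seymour. Graph minors. V. Excluding a planar graph. \emph{J. Combin. Theory Ser. B}, 41:92--114, 1986.

\bibitem{TT} R.~Tamassia and I.~G. Tollis. A unified approach to visibility representations of planar graphs. \emph{Discrete Comput. Geom.}, 1:321--341, 1986.

\bibitem{Thomason} A.~Thomason. An extremal function for contractions of graphs. \emph{Math. Proc. Cambridge Philos. Soc.}, 95:261--265, 1984.

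\end{thebibliography}

\end{document}
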